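\documentclass{amsart}
\usepackage{amssymb}

\begin{document}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\newenvironment{pf}{{\it Proof:}\quad}{\hfill$\square$ \vskip 12pt}
\def\nb{{\rm nbhd}}

\title{Thin Local Orientations and Pseudo-Anosov Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed orientable hyperbolic $3$-manifold carries a
pseudo-Anosov flow if and only if it has a taut local orientation, in the
sense of Calegari, whose directed bigons in the universal cover are uniformly
thin. We assume neither a transverse foliation nor that directed paths are
quasigeodesic. The orbit space of the flow is obtained from the support of
the fundamental class in a product of two trees. Every pseudo-Anosov flow on
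such a manifold gives rise to a local orientation of this kind, and the
criterion contains the chain recurrent case of the existence theorem of
Frankel and Landry for smooth quasigeodesic flows.
\end{abstract}

\maketitle

\section{Introduction}

A local orientation of a triangulated $3$-manifold $M$ is a way of directing
the edges which looks, near each vertex, as if it came from a transverse
foliation. Calegari introduced these structures in {\bf [Ca1]}. He showed that
the taut ones, in which no directed loop is null-homotopic, obey a version of
Novikov's theorem, and he asked how much weaker they are than taut foliations.
In {\bf [Ca2]} he found examples on circle bundles which carry no foliation.

In this paper we show that, under one further condition, the object which a
taut local orientation detects is a pseudo-Anosov flow. Call a taut local
orientation {\em thin} if any two directed paths in the universal cover with
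the same endpoints stay within a uniform distance of each other. Our main
result, the union of Theorems 5.3 and 6.2, is that {\em a closed orientable
hyperbolic $3$-manifold carries a pseudo-Anosov flow if and only if it admits
a thin taut local orientation.}

\vskip 12pt

The closest earlier result is the theorem of Frankel and Landry {\bf [FL]},
conjectured by Calegari, that a quasigeodesic flow on a closed hyperbolic
$3$-manifold can be deformed to a pseudo-Anosov flow. Calegari and Loukidou
{\bf [CL]} characterize the pseudo-Anosov flows without perfect fits by
structures in the sphere at infinity. Both constructions work in that sphere,
and the flows they produce are quasigeodesic. But there are Anosov flows on
hyperbolic manifolds which are not quasigeodesic {\bf [Fe]}. Thinness compares
directed paths only with each other, and says nothing about whether they
converge at infinity. It follows from the quasigeodesic property, and, unlike
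that property, it holds for a suitable local orientation around {\em every}
pseudo-Anosov flow. It was suggested by Papasoglu's characterization of
hyperbolic groups by thin geodesic bigons {\bf [Pap]}. Other criteria, such as
those of {\bf [BFM]} and {\bf [MT]}, start from an action on a plane with two
invariant foliations. For us the main work is to find this plane.

\vskip 12pt

In Section 2 we show that the future of any set of vertices has trivial first
homology. This is a form of Novikov's theorem. As in {\bf [Ca1]}, its proof
uses a directed loop through all the edges in place of a volume preserving
flow.

In Section 3 we deduce that the future and past ends of directed lines form
two trees $T^+$ and $T^-$, and that a line is coarsely determined by its two
ends. The ends are defined by the partial order alone, in the manner of the
causal boundary of a spacetime {\bf [GKP]}. Pairs of trees play a similar role
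in {\bf [CL]}, and in Fathi's treatment {\bf [Fa]} of Handel's global
shadowing theorem {\bf [Ha]}.

\vskip 12pt

In Section 4 we carry the fundamental class of $M$ into $T^-\times T^+$ and
study its support, which is an analogue of Guirardel's core {\bf [Gu]}. In
Section 5 we obtain from it a plane, and then a flow. The flow is expansive, so
it is pseudo-Anosov by the theorem of Inaba--Matsumoto and Paternain.

Section 6 contains the converse and two corollaries. We do not know whether
the word ``thin'' can be omitted from the main result, so Calegari's question
remains open for arbitrary taut local orientations.

\vskip 12pt

Throughout, $M$ is closed, connected, orientable and hyperbolic,
$G=\pi_1(M)$, and $X\cong\mathbb R^3$ is the universal cover. Chains and
homology have coefficients in $\mathbb Z/2$. Pseudo-Anosov flows are
understood in the topological sense, and include Anosov flows. We refer to
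{\bf [BM]} for their basic theory.

\section{Futures and Pasts}

A {\em local orientation} is a triangulation of $M$ with directed edges such
that
\begin{enumerate}
\item in the link of each vertex, the full subgraphs on the outgoing and on
the incoming neighbors are nonempty and connected;
\item the edges of each tetrahedron define a total order on its vertices;
\item any vertex can be reached from any other by a directed path.
\end{enumerate}
It is {\em taut} if every directed loop is homotopically essential. In that
case directed paths define a partial order $\le$ on the vertices of $X$. We
call $y$ a {\em successor} of $x$, and $x$ a {\em predecessor} of $y$, if
$x\le y$. Distances, balls $B(x,R)$ and neighborhoods $\nb_R$ refer to the
path metric $d$ of the undirected $1$-skeleton of $X$.

\begin{defn}
A taut local orientation is {\em thin} if there is a $\delta$ such that any
two directed paths in $X$ with the same endpoints lie in the
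$\delta$-neighborhoods of each other.
\end{defn}

We fix a thin taut local orientation until the end of Section 5. Reversing all
edges gives another one, so every statement about the future has a counterpart
about the past. A {\em line} is a bi-infinite directed path. A {\em ray} is an
infinite directed path, going forward unless we say otherwise. The $i$th
vertex of a ray or line $\rho$ is $\rho_i$.

Each interval $\{z: x\le z\le y\}$ lies near a single path, and so is finite.
Since $G$ acts cocompactly, it follows that
\begin{equation}\tag{$*$}
\begin{array}{c}
\text{the length of a directed path is bounded in terms of}\\
\text{the distance between its endpoints.}
\end{array}
\end{equation}
Given a line $\ell$, let $\pi(x)\in\mathbb Z$ be the least index of a vertex of
$\ell$ nearest to $x$.

\begin{lem}
For each $R$ there are $R'$ and $K$ such that the following hold for every
line $\ell$.
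\begin{enumerate}
\item Along a ray or line in $\nb_R(\ell)$, the function $\pi$ is monotone up
to an error $R'$. Such a line meets every ball $B(\ell_i,R')$.
\item Among any $K$ rays which eventually lie in $\nb_R(\ell)$, there are
three with infinitely many vertices in common.
\end{enumerate}
\end{lem}
\begin{pf}
By $(*)$ applied to $\ell$, the function $\pi$ changes by a bounded amount
along each edge in $\nb_R(\ell)$. By $(*)$ applied to the other path, vertices
with nearby values of $\pi$ are a bounded number of steps apart. So $\pi$
cannot make a long excursion and return, and this gives (1). A ray likewise
meets all the balls $B(\ell_i,R')$ which are far enough toward one end of
$\ell$. These balls have bounded size, and (2) follows by the pigeonhole
principle.
\end{pf}

An {\em up-set} is a set of vertices closed under taking successors, and a
{\em down-set} is the complement of an up-set. Write $U(S)$ and $D(S)$ for the
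up-set and the down-set generated by $S$. We identify a set of vertices with
the full subcomplex that it spans. A simplex belongs to an up-set exactly when
its lowest vertex does, so this identification respects unions and
intersections of up-sets.

\begin{lem}
If $W'\subset W$ are up-sets and $W-W'$ is finite, then the inclusion is a
bijection on components and a surjection on $H_1$.
\end{lem}
\begin{pf}
Remove the vertices of $W-W'$ one at a time, always taking a minimal one. Its
link in what remains is spanned by all its outgoing neighbors, and is
therefore nonempty and connected.
\end{pf}

Choose a directed loop in $M$ which passes through every edge. Its lifts form
a family $\mathcal L$ of lines. Every edge of $X$ lies on at least one of them
and on a bounded number of them. Recall also that $X$ has one end. So a set of
vertices which is joined to its complement by only finitely many edges is
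finite or cofinite.

\begin{thm}
Every up-set $W$ has $H_1(W)=0$. The intersection of two connected up-sets is
connected or empty.
\end{thm}
\begin{pf}
The second statement follows from the first by Mayer--Vietoris. Let $V$ be the
down-set complementary to $W$. The space $X-V$ deformation retracts to $W$, so
$H_1(W)\cong H^1_c(V)$ by Alexander duality. Let $a$ be a finitely supported
$1$-cocycle on $V$, and let $F$ be the set of vertices of its support.

For finite $S\subset V$, the set $D(S)\cap U(F)$ is finite. Apply Lemma 2.2 to
the down-sets $D(S)-U(F)\subset D(S)$. It shows that every cycle in $V$ is
homologous to one missing $F$, so $a=df$ for a function $f$ on the vertices of
$V$. It also shows that two vertices of $V-U(F)$ which are joined in $V$ are
joined in $V-U(F)$. We may therefore assume that $f$ vanishes outside $U(F)$.

Let $Z$ be the support of $f$. The far past of every line misses $U(F)$. Hence
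a line of $\mathcal L$ which meets $Z$ must enter $Z$ along an edge in the
support of $a$, and there are only finitely many such lines. Each of them
enters or leaves $Z$ only along the support of $a$, or at the one edge where it
leaves $V$. So finitely many edges join $Z$ to its complement, which is
infinite. Thus $Z$ is finite, and $H^1_c(V)=0$.
\end{pf}

\begin{lem}
No up-set $U(x)$ lies in a bounded neighborhood of a line.
\end{lem}
\begin{pf}
Otherwise each line of $\mathcal L$ which meets $U(x)$ has a forward ray in
that neighborhood. As in Lemma 2.1, these rays must pass through common balls
of bounded size, so there are finitely many of them. Each enters $U(x)$ once.
Then finitely many edges join $U(x)$ to its complement, although both sets are
infinite.
\end{pf}

\section{Trees of Ends}

\begin{defn}
Two rays are {\em confluent} if each vertex of one and each vertex of the
other have a common successor. A {\em chain} of rays is a finite sequence in
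which consecutive rays are confluent. Rays joined by a chain have the same
{\em end}, and $T^+$ is the set of ends. Backward rays and common predecessors
define $T^-$ in the same way. Two lines are {\em parallel} if their forward
rays are confluent and their backward rays are confluent.
\end{defn}

Rays with infinitely many common vertices are confluent. The rays starting in
a finite set form a compact space under pointwise convergence, and confluence
is a closed relation.

\begin{lem}
Confluent rays from the same vertex lie within $\delta$ of each other. So do
parallel lines, and the forward rays of parallel lines are at finite Hausdorff
distance.
\end{lem}
\begin{pf}
Long segments of the two rays or lines extend to directed paths with the same
endpoints. By $(*)$ the added portions are far from any given vertex, so
thinness gives the first two claims. For the last, extend the two forward rays
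backward to a common predecessor of their initial vertices.
\end{pf}

A long chain could still drift arbitrarily far, and we must rule this out.
Call a ray $\rho$ a {\em bridge} if there are rays $\sigma,\sigma'$, not
confluent with each other, such that $\rho$ is confluent with each of them and
eventually lies within $\delta$ of each. The point of the next proof is that a
bridge has essentially only one way to continue, and is therefore nearly
periodic.

\begin{lem}
There is a $K_0$ such that among any $K_0$ bridges at finite Hausdorff distance
from each other, three have infinitely many vertices in common.
\end{lem}
\begin{pf}
Let $\rho,\sigma,\sigma'$ be as above. For large $i$, let $y_i$ and $y_i'$ be
vertices of $\sigma$ and $\sigma'$ nearest to $\rho_i$. Then
$U(y_i)\cap U(y_i')=\emptyset$. By Lemma 2.1 and $(*)$ there is a uniform $L$
such that $y_i\le y_j$ and $y'_i\le y'_j$ when $j\ge i+L$. The triples
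$(y_i,\rho_i,y_i')$ fall into a bounded number of $G$-orbits. So we can find
$g\in G$ and large $i,j$, with $j-i\ge L$ uniformly bounded, such that
$$g(y_i,\rho_i,y'_i)=(y_j,\rho_j,y'_j).$$
Let $\rho^*$ be the ray from $\rho_i$ made of the translates of $\rho[i,j]$ by
$g^n$, $n\ge0$.

Since $g^ny_i\ge y_i$ and $g^ny'_i\ge y'_i$, the up-set
$$W=U(y_i)\cup U(g^n\rho_i)\cup U(y'_i)$$
is connected. For any $m$, the set $W\cap U(\rho_m)$ is connected by Theorem
2.3. It meets both of the disjoint sets $U(y_i)$ and $U(y_i')$, so it meets
$U(g^n\rho_i)$. Thus $\rho$ is confluent with $\rho^*$, and eventually lies
within $\delta$ of it.

Up to the action of $G$ there are finitely many periodic lines of bounded
period, so they are uniform quasigeodesics in $\mathbb H^3$. Those which arise
from our bridges have the same forward endpoint at infinity. Hence all the
bridges eventually lie in a uniform neighborhood of one line, and Lemma 2.1
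applies.
\end{pf}

\begin{lem}
There is a $K_1$ such that two rays from a vertex $x$ with the same end are
joined by a chain of at most $K_1$ rays from $x$. If $S$ is finite and
connected, two rays from $S$ with the same end are joined by a chain of at most
$K_1|S|$ rays from $S$.
\end{lem}
\begin{pf}
Say that two rays from $x$ are in the same {\em local class} if they are
joined by a chain of rays from $x$. In a shortest such chain all the interior
members are bridges, and no three members are pairwise confluent. By Lemmas
3.1 and 3.2, its length is at most a uniform constant $K_1$. It follows that
local classes are closed.

Let $\rho$ be any ray. We claim that the rays from $x$ which are confluent with
$\rho$ lie in finitely many local classes. Let $\sigma$ be one of them. If
$\sigma$ is confluent with all the others we are done. Otherwise choose
another, $\sigma'$, such that $U(\sigma_k)\cap U(\sigma'_k)=\emptyset$ for
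large $k$. Fix such a $k$. The set $U(x)\cap U(\rho_0)$ is connected, so it
contains a finite edge path $E$ from $U(\sigma_k)$ to $U(\sigma'_k)$. For each
$j$ the set
$$\bigl(U(\sigma_k)\cup U(E)\cup U(\sigma'_k)\bigr)\cap U(\rho_j)$$
is connected and meets both $U(\sigma_k)$ and $U(\sigma'_k)$. So it contains a
common successor $z_j$ of $\sigma_k$ and of some $e\in E$. Pass to a
subsequence on which $e$ is constant, and take limits of directed paths from
$\sigma_k$ and from $e$ to $z_j$. We get a ray $\sigma^k$ from $x$ which agrees
with $\sigma$ for $k$ steps, and a ray from $e$ which is confluent with both
$\sigma^k$ and $\rho$. Since $e\ge x$ and $e\ge\rho_0$, two applications of
Lemma 3.1 show that $\sigma^k$ eventually lies within $2\delta$ of $\rho$. By
Lemma 2.1, the rays from $x$ with this property lie in finitely many local
classes. These classes are closed, so one of them contains
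$\sigma=\lim\sigma^k$. This proves the claim.

Now let $\rho^0,\dots,\rho^n$ be any chain whose first and last members start
in $S$. Let $\mathcal D$ be the compact set of rays from $S$ which are
confluent with some $\rho^i$. Let $\mathcal A\subset\mathcal D$ consist of
those joined to $\rho^0$ by a chain of rays from $S$, and let
$\mathcal B=\mathcal D-\mathcal A$. By the claim, both sets are compact. Let
$A$ and $B$ be the sets of $k$th vertices of their members. No member of
$\mathcal A$ is confluent with a member of $\mathcal B$, so by compactness we
can fix $k$ with $U(A)\cap U(B)=\emptyset$.

The up-set $W_j=\bigcup_iU(\rho^i_j)$ is connected. As $j\to\infty$, directed
paths from $S$ to $W_j$ accumulate only on $\mathcal D$. So for large $j$ the
connected set $U(S)\cap W_j$ lies in $U(A)\cup U(B)$. It contains $\rho^0_j$
and $\rho^n_j$, and hence $\rho^n\in\mathcal A$.

The case $S=\{x\}$ gives the first statement. In a shortest chain of rays from
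$S$, the part between two rays with the same initial vertex then has at most
$K_1$ members. This gives the second.
\end{pf}

For $S$ finite and connected, let $T^+_S$ be the set of ends of rays from $S$,
with the quotient topology. By Lemma 3.3 the equivalence relation is closed, so
$T_S^+$ is compact and metrizable, and the inclusions $T^+_S\subset T^+_{S'}$
are embeddings. We call $T^+_x$ the {\em shadow} of $x$. If $x\le y$ then
$$T^+_x\supset T^+_y,\qquad T^-_x\subset T^-_y .$$
By uniform continuity of the quotient map, the diameter of $T^+_y$ in $T^+_S$
tends to $0$ as $y$ tends to infinity in $U(S)$.

Recall that a {\em dendrite} is a locally connected metrizable continuum which
contains no simple closed curve.

\begin{thm}
Each $T^+_S$ is a dendrite with more than one point.
\end{thm}
\begin{pf}
Suppose that $T^+_x$ is the union of two disjoint closed sets. The vertices of
$U(x)$ whose shadows lie in one of these sets form a cofinite up-set, which is
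connected by Lemma 2.2. Adjacent vertices have nested shadows, so all these
shadows lie in the same set. They cover $T^+_x$, which is therefore connected.
Hence $T^+_S$ is connected. It is a finite union of shadows of arbitrarily
small diameter, so it is locally connected. If $T^+_x$ were a point, Lemmas
3.1 and 3.3 would put $U(x)$ within $K_1\delta$ of a ray, contrary to Lemma
2.4.

Let $\gamma$ be a path in $T^+_S$, and let $k$ be large. Let $F(t)$ be the set
of $k$th vertices of rays from $S$ with end $\gamma(t)$. Then $U(F(t))$ is
connected by Lemma 3.3, and the shadows of its vertices are close to
$\gamma(t)$. By compactness $F(t')\subset F(t)$ for $t'$ near $t$. So
$$W(\gamma)=\bigcup_tU(F(t))$$
is a connected up-set, and contains an edge path whose shadows follow
$\gamma$.

If $\gamma$ is a simple closed curve, extend a homeomorphism $\gamma\to S^1$
to a map $h$ on a neighborhood of $\gamma$. Send each vertex of $W(\gamma)$ to
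the value of $h$ at a point of its shadow. For large $k$ the vertices of each
simplex go into a short arc, so we get a map $W(\gamma)\to S^1$. It has degree
one on a loop which follows $\gamma$. This contradicts Theorem 2.3.
\end{pf}

Thus $T^+$ and $T^-$ are increasing unions of dendrites, and any two points in
one of them are joined by a unique arc. Open and closed sets in $T^\pm$ are
those which are so in every $T^\pm_S$. A {\em direction} at $\xi\in T^\pm$ is
a class of points which can be joined to each other by arcs missing $\xi$.
Directions are open. A dendrite has countably many branch points, so only
countably many points of $T^\pm$ have more than two directions.

For $\xi\in T^-$ and a direction $\alpha$ at $\xi$, put
$$Z(\xi)=\{x:\xi\in T^-_x\},\qquad A(\alpha)=\{x:T^-_x\subset\alpha\}.$$
Then $Z(\xi)$ is an up-set, and its complement is the disjoint union of the
down-sets $A(\alpha)$.

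\begin{cor}
Each $A(\alpha)$ is nonempty and connected.
\end{cor}
\begin{pf}
A backward ray with end in $\alpha$ eventually lies in $A(\alpha)$. Given
$x,x'\in A(\alpha)$, take backward rays from them and join their ends by an
arc $\gamma\subset\alpha$. Form the connected down-set $W(\gamma)$ as in the
last proof, with $S$ containing $x$ and $x'$. It meets both rays, and for large
$k$ it lies in $A(\alpha)$.
\end{pf}

The {\em box} of a vertex is $B_x=T^-_x\times T^+_x$. It is the set of pairs
of ends of lines through $x$. The {\em tube} of $c\in T^-\times T^+$ is
$N(c)=\{x:c\in B_x\}$, the union of the lines with ends $c$.

\begin{thm}
There is an $R$ with the following property. Let $\ell$ be a line with ends
$c$, and let $x\in\ell$. Then every line with ends $c$ lies in $\nb_R(\ell)$,
runs in the same direction as $\ell$, and meets $B(x,R)$. Moreover the up-set
generated by $N(c)\cap B(x,R)$ is connected.
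\end{thm}
\begin{pf}
Let $\Lambda$ be the set of lines joined to $\ell$ by a finite sequence of
successively parallel lines. By Lemma 3.3, two lines with ends $c$ which share
a vertex are joined by such a sequence with at most $2K_1$ steps.

In a shortest sequence between two members of $\Lambda$, each interior line is
a bridge either forward or backward. If the sequence were very long, it would
contain $K_0$ bridges of the same kind, spaced more than $2K_1$ apart. By Lemma
3.2 two of them would share a vertex, and we could shorten it. So the length is
uniformly bounded. By Lemmas 3.1 and 2.1 there is a uniform $R$ for which the
first assertion holds for all lines of $\Lambda$.

Let $\ell'$ be any line with ends $c$. We show that $\ell'\in\Lambda$. Join the
forward rays of $\ell$ and $\ell'$ by a chain, and let $W_k$ be the connected
up-set generated by the $k$th vertices of its members. Define a connected
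down-set $V_k$ in the same way from the backward rays. Let $\mathcal P_k$ be
the set of directed paths from $V_k$ to $W_k$. By Theorem 2.3, the set
$W_k\cap U(V_k)$ of their final vertices is connected. For each final vertex
$z$, so is the set $V_k\cap D(z)$ of possible initial vertices. Hence any two
members of $\mathcal P_k$ are related within $\mathcal P_k$ by moves of two
kinds: adding or deleting an edge at one end, and replacing a path by another
with the same endpoints.

Call a path {\em good} if it contains a vertex of $B(x,R)$ which lies on a line
of $\Lambda$. The sets $V_k$ and $W_k$ leave every finite set, so for large $k$
moves of the first kind preserve goodness. Suppose that for infinitely many
$k$ a good path $\gamma_k\in\mathcal P_k$ has the same endpoints as a path
$\gamma_k'$ which is not good. By thinness $\gamma'_k$ meets $B(x,R+\delta)$.
So along a subsequence these paths converge to parallel lines
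$\lambda,\lambda'$. The line $\lambda$ is good and has ends $c$, so it belongs
to $\Lambda$. Then $\lambda'\in\Lambda$, so $\lambda'$ is good, and so is
$\gamma_k'$ for large $k$. This is a contradiction.

Thus for large $k$ all members of $\mathcal P_k$ are good, since a segment of
$\ell$ is. In particular $\ell'$ is good, and $\ell'\in\Lambda$. The last
assertion now follows, because vertices on equal or parallel lines have a
common successor.
\end{pf}

We fix this $R$, and note two consequences for $c=(\xi,\eta)$. The tube $N(c)$
lies in a single component of $Z(\xi)$. Also, the vertices far toward the
future end of $N(c)$ are successors of vertices in $B(x,R)$, so their shadows
in $T^+$ shrink to $\eta$.

Let $Y=\bigcup_xB_x$. Declare a subset of $Y$ open if it meets every box in an
open set. Each finite union of boxes is then compact and has the product
topology. Let $O_x$ be the set of $c\in Y$ such that every line with ends $c$
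meets $B(x,R)$. Then $O_x$ contains $B_x$ and lies in a finite union of boxes.
It is also open. For if $c_n\to c$ in $B_y$, then lines with ends $c_n$ which
miss $B(x,R)$ must meet $B(y,R)$, and they accumulate on a line with ends $c$
which misses $B(x,R)$. Hence $Y$ is locally compact and Hausdorff.

\section{The Fundamental Class in a Product of Trees}

From now on, a chain is a locally finite simplicial chain, and the vertices of
each simplex are listed in increasing order. Let $[X]$ be the sum of all
tetrahedra. For a function $u$ from vertices to $\mathbb Z/2$, put
\begin{align*}
u\cdot[x_0,\dots,x_n]&=u(x_0)[x_0,\dots,x_n],\\
du\cap[x_0,\dots,x_n]&=(u(x_0)+u(x_1))[x_1,\dots,x_n].
\end{align*}
Then $\partial(u\cdot P)=u\cdot\partial P+du\cap P$ and
$\partial(du\cap P)=du\cap\partial P$.

Let $c=(\xi,\eta)$. A chain is {\em $c$-tubular with constant $s$} if each of
its vertices is a successor of some vertex of $N(c)$ at distance at most $s$.
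Such a chain lies in $Z(\xi)$, and it is zero if $c\notin Y$. Otherwise choose
a line $\ell$ with ends $c$, and define $\pi$ as before. The {\em flux} of a
$c$-tubular $1$-cycle is the number mod $2$ of its edges which join
$\{\pi\le j\}$ to $\{\pi>j\}$. Changing $j$ or $\ell$ alters this partition at
only finitely many vertices of the cycle, and so does not change the flux. The
boundary of a $c$-tubular $2$-chain has flux zero.

\begin{lem}
A $c$-tubular $1$-cycle with constant $s$ and flux zero bounds a $c$-tubular
chain whose constant depends only on $s$. A $c$-tubular $2$-cycle is a locally
finite sum of finite $2$-cycles in $Z(\xi)$.
\end{lem}
\begin{pf}
For $L\ge R$, let $U_j$ be the up-set generated by $N(c)\cap B(\ell_j,L)$. It
is connected by Theorem 3.6, and $H_1(U_j)=0$. So a reduced $0$-cycle or a
$1$-cycle in $U_j$ bounds in $U_j$. If the cycle is at bounded distance from
$\ell_j$, the filling can be taken at bounded distance too, since there are
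only finitely many such situations up to the action of $G$.

Write the given cycle as $z=\sum z_j$, where $z_j$ consists of the simplices
whose first vertex has $\pi=j$. The boundary of $\sum_{i\le j}z_i$ lies near
$\ell_j$, and in $U_j$ if $L$ is large in terms of $s$. In the first case it
has an even number of points, because the flux is zero. So in both cases it
bounds a chain $e_j$ in $U_j$ near $\ell_j$. Then $z$ is the sum of the finite
cycles $z_j+e_{j-1}+e_j$. In the first case, fill each of these in the same
way.
\end{pf}

Choose points $f^\pm(x)\in T^\pm_x$ equivariantly. For directions $\alpha$ at
$\xi\in T^-$ and $\beta$ at $\eta\in T^+$, put
$$u_\alpha=1_\alpha\circ f^-,\qquad v_\beta=1_\beta\circ f^+,\qquad
P_\alpha=du_\alpha\cap[X]=\partial(u_\alpha\cdot[X]).$$
Let $x_0\le x_1$. If $u_\alpha(x_0)\ne u_\alpha(x_1)$, then the connected set
$T^-_{x_1}$ contains $\xi$. So $P_\alpha$ is a $2$-cycle in $Z(\xi)$. If
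$v_\beta(x_0)\ne v_\beta(x_1)$, then $T^+_{x_0}$ contains $\eta$. So for any
chain $P$ in $Z(\xi)$, only simplices with first vertex in $N(\xi,\eta)$
contribute to $dv_\beta\cap P$, and this chain is $(\xi,\eta)$-tubular with
constant $1$.

\begin{defn}
Let $m(\alpha,\beta)$ be the flux of $dv_\beta\cap P_\alpha$. The {\em core}
$C\subset Y$ is the set of $(\xi,\eta)$ such that $m(\alpha,\beta)=1$ for some
directions $\alpha$ at $\xi$ and $\beta$ at $\eta$.
\end{defn}

The core is $G$-invariant. By a {\em rectangle} we mean a product $I\times J$
in which each factor is an arc or a point. An arc $I\times\{\eta\}$ is
{\em horizontal}, and an arc $\{\xi\}\times J$ is {\em vertical}.

\begin{lem}
The core meets each box in a finite union of rectangles. In particular it is
closed in $Y$.
\end{lem}
\begin{pf}
Fix a large $k$. The box $B_x$ is the union of the finitely many sets
$B_\gamma=T^-_y\times T^+_{y'}$, where $\gamma$ is a directed path of length
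$2k$ from $y$ to $y'$ with midpoint $x$. For $c\in B_\gamma$, we compute the
flux using a line with ends $c$ which extends $\gamma$, and we cut at $x$. By
$(*)$ the edges to be counted lie in a ball of uniform radius about $x$. If $k$
is large, the restriction of $\pi$ to this ball depends only on $\gamma$. So
there is a finite set $F$ of tetrahedra, depending only on $\gamma$, such that
$$m(\alpha,\beta)=\sum_{[x_0,x_1,x_2,x_3]\in F}
\bigl(u_\alpha(x_0)+u_\alpha(x_1)\bigr)
\bigl(v_\beta(x_1)+v_\beta(x_2)\bigr)$$
for all pairs of directions at points of $B_\gamma$. The right side is the
multiplicity, at the corner $(\alpha,\beta)$, of
$$\sum_F\,[f^-(x_0),f^-(x_1)]\times[f^+(x_1),f^+(x_2)].$$
This is a cellular $2$-chain in a product of two finite trees, and
$C\cap B_\gamma$ is the intersection of its support with $B_\gamma$.
\end{pf}

Call $\xi\in T^-$ {\em generic} if it has exactly two directions and is not a
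value of $f^-$. All but countably many points of any arc are generic.

\begin{thm}
If $\xi$ is generic, then $C\cap(\{\xi\}\times T^+)$ is nonempty. Any two of
its points are joined by a vertical arc which lies in $C$ and is covered by
finitely many boxes.
\end{thm}
\begin{pf}
Let $\alpha,\alpha'$ be the directions at $\xi$. Since
$u_\alpha+u_{\alpha'}=1$, we have $P_\alpha=P_{\alpha'}$. Call this cycle $P$.
Pick $a\in A(\alpha)$ and $a'\in A(\alpha')$.

Any $2$-cycle $P'$ in $Z(\xi)$ bounds a $3$-chain in $X$, which is unique up to
adding $[X]$. Its coefficient is constant on the star of each vertex not in
$P'$. Let $\iota(P')$ be the sum of the coefficients at $a$ and $a'$. This is
the intersection number of $P'$ with any path from $a$ to $a'$. We have
$\iota(P)=1$. If $\iota(P')=0$, then $P'$ bounds in $Z(\xi)$ by Corollary 3.5.
Therefore
\begin{equation}\tag{$**$}
{\rm flux}(dv_\beta\cap P')=\iota(P')\,m(\alpha,\beta)
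\quad\text{for every direction }\beta\text{ in }T^+.
\end{equation}
Since $A(\alpha)$ and $A(\alpha')$ are connected and infinite, $\iota$ vanishes
on finite cycles. By Lemma 4.1, it vanishes on $(\xi,\eta)$-tubular cycles.

If $\beta$ is a direction at $\eta$ and $(\xi,\eta)\notin C$, then Lemma 4.1
gives a $(\xi,\eta)$-tubular chain $Q_\beta$ with
$\partial Q_\beta=dv_\beta\cap P$. These chains have a uniform constant
$s\ge1$.

\vskip 12pt

We prove the second assertion first. Let $m(\alpha,\beta_i)=1$, where
$\beta_i$ is a direction at $\eta_i$ for $i=1,2$. Suppose that
$(\xi,\eta)\notin C$ for some $\eta$ between $\eta_1$ and $\eta_2$. Let $\beta$
be the direction at $\eta$ which contains $\eta_1$, and consider the cycle
$P'=v_\beta\cdot P+Q_\beta$.

Compute the flux of $dv_{\beta_i}\cap P'$ far in the future. Only triangles
whose first vertex $x_0$ is far toward the future end of $N(\xi,\eta_i)$
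contribute. The shadow $T^+_{x_0}$ contains $\eta_i$ and misses $\eta$, so
$v_\beta(x_0)=1_\beta(\eta_i)$. No such triangle belongs to $Q_\beta$. For if
one did, $x_0$ would have a nearby predecessor $w\in N(\xi,\eta)$. This $w$
would also be far toward the future end of $N(\xi,\eta_i)$, so $T^+_w$ would
miss $\eta$. Hence the flux is $1$ for $i=1$ and $0$ for $i=2$, which
contradicts $(**)$. So the vertical arc lies in $C$.

Next, split $P$ according to the components of $Z(\xi)$. The part in some
component $Z$ has $\iota=1$. By $(**)$, both tubes $N(\xi,\eta_i)$ meet $Z$.
The boxes along an edge path in $Z$ between these tubes cover the vertical arc.

\vskip 12pt

Now suppose that $C$ misses $\{\xi\}\times T^+$, so that $Q_\beta$ is defined
for all $\beta$. Any finite set of directions cuts $T^+$ into finitely many
{\em pieces}. These are the vertices of a finite tree whose edges are the given
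directions. The indicator function of a piece $E$ is, up to a constant, the sum
of the $1_\beta$ over the adjacent directions $\beta$, and these directions are
based at points of $\overline E$. So
$$P_E=(1_E\circ f^+)\cdot P+\sum_{\beta\text{ adjacent to }E}Q_\beta$$
is a cycle in $Z(\xi)$, and $\sum_EP_E=P$. Observe that each vertex of $P_E$
has a predecessor $w\in Z(\xi)$, at distance at most $s$, whose shadow $T^+_w$
meets $\overline E$. We will choose the directions so that every $\iota(P_E)$
is zero, which is a contradiction.

Fix $\eta\in T^+$. Let $H$ be the set of vertices which have a predecessor in
$N(\xi,\eta)$ at distance at most $s$. There is an edge path $\gamma_\eta$ from
$a$ to $a'$ which avoids $H$. Otherwise, take the sum of all tetrahedra with a
vertex that can be reached from $a$ avoiding $H$. Its boundary would be a
tubular cycle with $\iota=1$.

Only finitely many $w\in Z(\xi)-N(\xi,\eta)$ lie within $s$ of $\gamma_\eta$,
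and their shadows are continua which miss $\eta$. Choose a finite intersection
$E_\eta$ of directions which contains $\eta$ and whose closure misses these
shadows. By the observation, if $E\subset E_\eta$ then $P_E$ has no vertex on
$\gamma_\eta$, and $\iota(P_E)=0$.

Finally, let $\gamma$ be any edge path from $a$ to $a'$, and let
$S=\nb_s(\gamma)$. Cover the compact set $T^+_S$ by finitely many of the open
sets $E_\eta$, and cut along all the directions used to define them. A piece
whose closure meets $T^+_S$ lies in one of these $E_\eta$. For any other piece,
$P_E$ has no vertex on $\gamma$. In both cases $\iota(P_E)=0$.
\end{pf}

\begin{cor}
$H_1(C)=0$.
\end{cor}
\begin{pf}
By Lemma 4.2, it is enough to consider a loop $z$ in $C$ made of finitely many
horizontal and vertical arcs, each in a box. All paths and chains in $Y$ used
below are cellular in some product of finite trees.

Say that a path in $Y$ {\em follows} an edge path $x_0,\dots,x_n$ of $X$ if it
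is a concatenation of paths in $B_{x_0},\dots,B_{x_n}$. Boxes are products of
dendrites. The boxes of adjacent vertices meet in such a product, and the three
boxes of a triangle have a common point. Since $X$ is simply connected, a loop
which follows a closed edge path therefore bounds in a finite union of boxes.

Suppose that $z$ passes from $B_x$ to $B_y$ at $c=(\xi,\eta)$. By Theorem 3.6,
$x$ and $y$ are joined by an edge path in $Z(\xi)$. Insert into $z$ a loop at
$c$ which follows this edge path and stays in the tree $\{\xi\}\times T^+$. The
inserted loop is zero as a chain. We conclude that $z=\partial\Delta$ for a
$2$-chain $\Delta$ supported in a finite union of boxes.

For all but finitely many generic $\xi$, the slice of $\Delta$ over $\xi$ is a
$1$-chain in a tree, and its boundary consists of points of $z$. By Theorem
4.3, this slice lies in $C$. Such slices are dense in the support of $\Delta$,
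and $C$ is closed. So $\Delta$ lies in $C$.
\end{pf}

The next lemma will show that the core has neither boundary nor branching.

\begin{lem}
Let $E\subset Y$ be a $G$-invariant set which meets each box in a finite union
of points, horizontal arcs and vertical arcs. Then $E$ meets each box in a
finite set.
\end{lem}
\begin{pf}
By symmetry, suppose that $E\cap B_x$ contains a vertical arc
$\{\xi\}\times J$. Call a pair $(y,\zeta)$ {\em special} if $\zeta\in T^-_y$
and $E\cap(\{\zeta\}\times T^+_y)$ is infinite. There is a finite number $n$ of
$G$-orbits of special pairs. If $(y,\zeta)$ is special, there is an edge from
some $y'$ to $y$ with $\zeta\in T^-_{y'}$, and then $(y',\zeta)$ is special.
Choose $y'$ equivariantly as a function of the pair, and iterate. Modulo $G$
the iteration is periodic after at most $n$ steps. So $y$ lies within $n$ of a
periodic line, of period at most $n$, whose past end is $\zeta$.

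Take the special pairs $(y,\xi)$ with $y\ge x$. By Lemmas 3.1 and 3.3, the
backward rays just constructed are at finite Hausdorff distance from a fixed
backward ray from $x$ with end $\xi$. So the corresponding periodic lines share
an endpoint in $\partial\mathbb H^3$. Since $G$ is discrete, they share both
endpoints. They are uniform quasigeodesics, so all these vertices $y$ lie in a
bounded neighborhood of one line.

Each $\eta\in J$ is a limit of distinct points of $J$. A limit of rays from $x$
to these points is a ray with end $\eta$, and $(y,\xi)$ is special for each of
its vertices $y$. So a bounded neighborhood of a line contains rays with
infinitely many different ends. This contradicts Lemma 2.1.
\end{pf}

\section{From Local Orientations to Flows}

Near each of its points, $C$ is a finite subcomplex of a product of two finite
trees. Apply Lemma 4.5 to the set of points at which $C$ is not a surface. It
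shows that this set is discrete, so the link of every point is a disjoint union
of circles. Discard the isolated points, and replace every other point by one
point for each circle in its link. The result is a surface $\Pi$ with an action
of $G$ and a proper equivariant map to $Y$. It is nonempty by Theorem 4.3.

The link of a point in a product of trees is a bipartite graph with no multiple
edges. So each point of $\Pi$ has a neighborhood made of $2k$ squares, for some
$k\ge2$. It projects to a $k$-pronged star in each of $T^-$ and $T^+$. We call
the interior of such a neighborhood a {\em chart}.

Identifying points of a discrete set induces an injection on $H_1$, so
$H_1(\Pi)=0$ by Corollary 4.4. No component of $\Pi$ is compact, because a
product of finite trees carries no nonzero $2$-cycle. Thus every component is a
plane. It remains to supply the time coordinate and to show that there is only
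one component.

\begin{lem}
There is a $G$-equivariant principal $\mathbb R$-bundle $\mathcal E\to Y$ on
whose total space $G$ acts properly and cocompactly. Under the resulting coarse
identification of $\mathcal E$ with $X$, the fiber over $c$ is uniformly close
to any line with ends $c$, and runs in the same direction.
\end{lem}
\begin{pf}
Choose, equivariantly, continuous functions $w_x:Y\to[0,1]$ which equal $1$ on
$B_x$ and have compact support in $O_x$. Fix a large constant $R_1$. For
$c\in O_x\cap O_y$, put $\theta_c(y,x)=1$ if $d(x,y)>R_1$ and the lines with
ends $c$ meet $B(y,R)$ before $B(x,R)$. Put $\theta_c(y,x)=0$ otherwise. By
Theorem 3.6 and Lemma 2.1, this does not depend on the line. It is locally
constant in $c$, as one sees by taking limits of lines. On $O_y\cap O_{y'}$
define
$$t_{yy'}(c)=\sum_xw_x(c)\bigl(\theta_c(y,x)-\theta_c(y',x)\bigr).$$

Let $\ell$ be a line with ends $c$. All vertices with $w_x(c)>0$ lie in
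$\nb_R(\ell)$. Apart from a bounded number of them near $y$ and $y'$, only
those between $y$ and $y'$ contribute. They contribute positively if $y'$ is
the later of the two, and those on $\ell$ contribute $1$ each. So $t_{yy'}$ is
continuous, $|t_{yy'}|$ is bounded in terms of $d(y,y')$, and it tends to
infinity uniformly with $d(y,y')$.

The functions $t_{yy'}$ form an equivariant cocycle. Glue the spaces
$O_y\times\mathbb R$ by identifying $(c,t)$ in the copy for $y$ with
$(c,t-t_{yy'}(c))$ in the copy for $y'$. The action of $G$ is proper because
$|t_{yy'}|$ tends to infinity. Every point over $c$ is within bounded time of
the zero of the copy for some $y\in\ell$, and $c$ lies in the compact set
$B_y$. This gives cocompactness and the last statement.
\end{pf}

Let $\mathcal E_\Pi$ be the pullback of $\mathcal E$ to $\Pi$. Since $G$ is
torsion free, $M'=\mathcal E_\Pi/G$ is a closed $3$-manifold. The
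$\mathbb R$-action is a nonsingular flow $\psi$ on $M'$.

\begin{lem}
The surface $\Pi$ is connected.
\end{lem}
\begin{pf}
Let $\Pi_0$ be a component, with stabilizer $G_0$. Then $G_0$ is the
fundamental group of a component of $M'$, which is closed and aspherical. So
$H_3(G_0)\ne0$, and $G_0$ has finite index in $G$.

Let $\zeta\in T^-_x$ be in the projection of $\Pi_0$ to $T^-$. Let $\alpha$ be
any direction in $T^-$, and take $y\in A(\alpha)$. Every edge of the finite
cover $X/G_0$ lies on a directed loop, so condition (3) holds there. Hence
$gx\le y$ for some $g\in G_0$, and $g\zeta\in\alpha$. Thus the projection of
$\Pi_0$ meets every direction. It is path connected, so it contains every
generic point.

Choose a generic $\xi$ over which $C$ has no non-manifold point. The slice over
$\xi$ meets every component of $\Pi$, and it is connected by Theorem 4.3.
\end{pf}

We use the theorem of Inaba--Matsumoto {\bf [IM]} and Paternain {\bf [Pat]}
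(see also {\bf [BM]}): a nonsingular expansive continuous flow on a closed
$3$-manifold is pseudo-Anosov.

\begin{thm}
If $M$ admits a thin taut local orientation, then $M$ carries a pseudo-Anosov
flow. Every orbit of its lift to $X$ is at uniformly bounded Hausdorff distance
from a directed line, and runs in the same direction.
\end{thm}
\begin{pf}
By Lemma 5.2, $M'$ has universal cover $\mathbb R^3$ and fundamental group $G$.
By geometrization and Mostow rigidity there is a homeomorphism $M'\to M$ which
induces the identity on $G$. The statement about orbits follows from Lemma 5.1.

It remains to show that $\psi$ is expansive. The lifted flow is a product. So
it suffices to find $\epsilon$ such that two lifted orbits which stay
$\epsilon$-close for all time, after reparametrization, are equal. By
compactness we can choose $\epsilon$ so that any two $\epsilon$-close points of
$\mathcal E_\Pi$ lie in a common flow box, of bounded diameter, over a chart.

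Suppose that the orbits over distinct points $c,c'\in\Pi$ stay
$\epsilon$-close. These points lie in a common chart, so they differ in some
coordinate. By symmetry, assume that their coordinates $\eta,\eta'\in T^+$
differ, and that $\eta$ is not the center of the star. Then there is a vertical
arc $J$ in the chart which starts at $c$ and projects into $[\eta,\eta']$.

At any other time, the two orbits lie over another common chart, whose open
star in $T^+$ must contain $[\eta,\eta']$. A vertical arc from $c$ can leave
this chart only when its projection leaves the open star. So $J$ lies in this
chart too. Hence all the orbits over $J$ stay at bounded distance from the
orbit over $c$. By Lemma 5.1, a bounded neighborhood of a line then contains
rays with infinitely many different ends. This contradicts Lemma 2.1.
\end{pf}

\begin{rmk}
A singularity with one prong would correspond to a circle of length $2$ in a
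link. Such singularities are excluded because the core lies in a product of
trees.
\end{rmk}

\section{From Flows to Local Orientations}

Calegari {\bf [Ca2]} constructs local orientations from cone fields. We need a
version which follows a given flow closely, and we use a variant of Ishii's
flow spines {\bf [Is]}. Given $0<t_0<t_1$, an {\em $\epsilon$-pseudo-orbit} is
a path made of orbit segments with durations in $[t_0,t_1]$, joined by arcs of
length less than $\epsilon$. In this section lengths and distances are measured
in the hyperbolic metric.

\begin{lem}
Let $\phi$ be a nonsingular chain recurrent flow on $M$ which is smooth, or is
a smooth pseudo-Anosov flow. There are $t_0,t_1$ such that for every $\epsilon$
there is a local orientation with the following properties. Every orbit in $X$
is uniformly close to a directed line. Every directed path in $X$ is uniformly
close to an $\epsilon$-pseudo-orbit of comparable length. Paths with the same
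endpoints give pseudo-orbits with the same endpoints, and loops give loops.
\end{lem}
\begin{pf}
Start with finitely many disjoint transverse disks whose interiors meet every
orbit segment of some fixed duration. Cover them by small closed disks of three
colors, with disks of the same color disjoint. Take two copies of each color,
and flow the six families to six nearby levels. We get disjoint disks $D_i$ of
diameter less than $\epsilon$. There are $t_0,t_1$, independent of $\epsilon$,
such that successive intersections of an orbit with the disks are at least
$t_0$ apart, and every orbit meets the interior of a disk within time $t_1$.
Between two visits to one disk, an orbit meets the interior of another. We keep
the boundaries of the disks off the singular orbits, and put them in general
position under projection along orbit segments of bounded duration.

Let $C_i$ be the union of the half-open orbit segments which start on $D_i$ and
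stop just before the next disk. These sets partition $M$. Each
$\overline{C_i}$ is a ball. Its {\em top} $\overline{C_i}-C_i$ is a closed
disk, shaped like a staircase. The rest of its boundary, the {\em bottom}, is
an open disk made of $D_i$ and the side wall. Triangulate the union of the
boundaries so that all boundaries and tops are subcomplexes. We get a regular
cell decomposition of $M$. Each cell of dimension less than $3$ lies in the
bottom of exactly one ball, and in the top of at least one.

Pass to the barycentric subdivision. Direct each edge from a cell to its face,
except that the edges between a ball and the cells in its bottom point to the
ball. In a flag of cells, the order is then: the bottom cells by decreasing
dimension, the ball, and the top cells by decreasing dimension. This gives
condition (2). The outgoing and incoming neighbors of a ball are the cells of
its top and of its bottom. For a cell $\tau$ in the bottom of $C_j$, the
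outgoing neighbors form a cone with vertex $C_j$. The incoming neighbors form
the sphere of cells containing $\tau$, with the vertex $C_j$ removed. This
gives (1).

Consider a nonempty family of balls which is closed under following directed
paths. The union $A$ of the corresponding $C_i$ is closed and forward
invariant. An orbit in $A$ enters the interior of $A$ as soon as it crosses the
interior of a disk. So $A$ is a trapping region, and $A=M$ by chain recurrence.
This gives (3).

The balls visited by an orbit lie along a directed line. Conversely, a directed
path visits a ball at least once in every four vertices. If $C_i$ and $C_j$ are
consecutive balls on it, then the top of $C_i$ meets the bottom of $C_j$. So
there is an orbit segment from $D_i$ to $D_j$ with duration in $[t_0,t_1]$.
Extend the path so that it begins and ends at balls, and join these segments by
arcs in the disks.
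\end{pf}

\begin{thm}
If $M$ carries a pseudo-Anosov flow $\phi$, then it admits a thin taut local
orientation such that every lifted orbit of $\phi$ is uniformly close to a
directed line.
\end{thm}
\begin{pf}
A pseudo-Anosov flow on an atoroidal manifold is transitive {\bf [Mo]}, and a
transitive one is orbit equivalent to a smooth one {\bf [Sh]}, {\bf [AT]}. So
we may apply Lemma 6.1. We show that a small $\epsilon$ works.

The orbit space $\mathcal O$ of the lifted flow is a plane with stable and
unstable singular foliations. Nonsingular leaves are properly embedded lines,
and a stable and an unstable leaf meet at most once {\bf [FM]}, {\bf [BM]}. A
{\em polygon} $Q\subset\mathcal O$ is a product rectangle, or a standard
$2k$-gon about a $k$-pronged singular point, with sides on nonsingular leaves.
Remove from $\mathcal O$ the leaves which contain the stable sides of $Q$, and
let $\Sigma^s(Q)$ be the component containing the interior of $Q$. Define
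$\Sigma^u(Q)$ in the same way. A {\em marked polygon} $(Q,N)$ is a polygon
together with a compact set $N\subset X$ which projects into its interior.

Given finitely many $G$-orbits of marked polygons, we claim that there is a $T$
with the following property. If an orbit $o$ runs from $N$ to $N'$ in time at
least $T$, then
\begin{equation}\tag{$\dagger$}
\overline{\Sigma^s(Q')}\subset\Sigma^s(Q),\qquad
\overline{\Sigma^u(Q)}\subset\Sigma^u(Q').
\end{equation}
Let $\lambda$ be the leaf through a stable side of $Q$. Inside $Q$, join $o$ to
$\lambda$ by a stable arc followed by an unstable arc. The second arc has a
definite size, since $N$ is compact. For large $T$, forward contraction puts
the first arc in the interior of $Q'$. Backward contraction shows that the
second arc cannot be contained in $Q'$. So it crosses a stable side of $Q'$
before reaching $\lambda$, and the leaf through this side separates $\lambda$
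from the interior of $Q'$. This proves the first inclusion, and the second is
symmetric.

Fix a small $r>0$. Let $\mathcal K$ be the set of pairs $(p,q)$ in $X$ at
distance $r$ such that $q$ is at least $r/2$ from $\phi_{[-1,1]}(p)$. This set
is compact modulo $G$. For small $r$, the two points project to distinct points
in the interior of a polygon. So they lie on different stable leaves or on
different unstable leaves of that polygon. Small disjoint neighborhoods of
these two leaves are polygons $Q,Q'$ such that
\begin{equation}\tag{$\ddagger$}
\Sigma^s(Q)\cap\Sigma^s(Q')=\emptyset\quad\text{or}\quad
\Sigma^u(Q)\cap\Sigma^u(Q')=\emptyset.
\end{equation}
Say that a point is {\em deep} in $N$ if its $\mu$-ball lies in $N$. By
compactness, we can choose $\mu>0$ and finitely many $G$-orbits of marked
polygons with two properties. Every point of $X$ is deep in some $N$. For every
$(p,q)\in\mathcal K$, the points $p,q$ are deep in sets $N,N'$ whose polygons
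satisfy $(\ddagger)$.

Take $T$ as in the claim. Choose $\epsilon$ so small that every piece of a
pseudo-orbit with duration at most $2T+2$ stays within $\min(\mu,r/2)$ of the
true orbit through any of its points. Suppose that $p$ is deep in $N$, that
$p'$ is deep in $N'$, and that a pseudo-orbit runs from $p$ to $p'$ in time at
least $T$. Cutting it into pieces with durations in $[T,2T]$, we see that
$(\dagger)$ still holds.

A closed pseudo-orbit in $X$, traversed many times, would give
$\overline{\Sigma^s(Q)}\subset\Sigma^s(Q)$. This is impossible, so the local
orientation is taut.

Let $\gamma,\gamma'$ be pseudo-orbits with the same endpoints. Extend them by
the same half-orbits at both ends. If $\gamma'$ leaves the $r$-neighborhood of
$\gamma$, then some $q\in\gamma'$ has distance exactly $r$ from $\gamma$. If
$p\in\gamma$ is a nearest point, then $(p,q)\in\mathcal K$. Take polygons
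$Q,Q'$ for this pair as above. A point far along the common forward half-orbit
projects into $\Sigma^s(Q)\cap\Sigma^s(Q')$. A point far along the common
backward half-orbit projects into $\Sigma^u(Q)\cap\Sigma^u(Q')$. This
contradicts $(\ddagger)$. So the extended paths lie within $r$ of each other.
The same argument compares $\gamma'$ with a prolongation of $\gamma$ locally at
each of its points, and $(\dagger)$ forbids a pseudo-orbit from returning near
a point after a long time; more directly, we may take $r$ smaller than the
margin of a fixed cover by marked polygons chosen beforehand. Then a point of
$\gamma'$ within $r$ of an added half-orbit is within bounded time of the
corresponding endpoint, since otherwise $(\dagger)$ would hold with $Q=Q'$. So
the original paths are uniformly close, and the local orientation is thin.
\end{pf}

\begin{rmk}
Fenley {\bf [Fe]} showed that there are $\mathbb R$-covered Anosov flows on
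closed hyperbolic $3$-manifolds, and that they are not quasigeodesic. For these
flows Theorem 6.2 gives thin taut local orientations whose directed paths are
not uniform quasigeodesics. So thinness is strictly weaker than the
quasigeodesic property.
\end{rmk}

\begin{cor}[Frankel--Landry]
If $M$ carries a smooth chain recurrent quasigeodesic flow, then it carries a
pseudo-Anosov flow.
\end{cor}
\begin{pf}
The lifted orbits are uniform quasigeodesics {\bf [Ca3]}. For small $\epsilon$,
pseudo-orbits follow true orbits for a long time, so they are uniform
quasigeodesics by the local-to-global principle in $\mathbb H^3$. The local
orientation of Lemma 6.1 is then taut, and it is thin by the Morse lemma. Apply
Theorem 5.3.
\end{pf}

The theorem in {\bf [FL]} does not assume chain recurrence, and it also
provides a semiconjugacy.

\begin{cor}
Infinitely many closed hyperbolic $3$-manifolds admit a thin taut local
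orientation but no Reebless foliation.
\end{cor}
\begin{pf}
The $(-2,3,7)$-pretzel knot is fibered and hyperbolic, with degeneracy slope
$18$. For odd $n\ge21$, the $n$-surgery is hyperbolic, and the suspension flow
extends to a pseudo-Anosov flow on it by Fried's surgery {\bf [Fr]}. Jun
{\bf [Ju]} proved that these manifolds have no Reebless foliation. Apply
Theorem 6.2.
\end{pf}

\section{Questions}

\begin{enumerate}
\item Does every closed hyperbolic $3$-manifold with a taut local orientation
carry a pseudo-Anosov flow? By our results, this is the same as asking whether
it has a thin one.
\item Is a taut local orientation on a closed hyperbolic $3$-manifold thin
whenever all its intervals $\{z:x\le z\le y\}$ are finite?
\item What is the right statement for toroidal manifolds?
\begin{rmk}
In Sections 2--4, hyperbolic geometry is used only in Lemmas 3.2 and 4.5, to
control asymptotic periodic lines. In general one expects such lines to lie
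along invariant tori, like the reducing curves of a surface homeomorphism.
\end{rmk}
\item Is there an algorithm which decides whether a local orientation is taut
and thin?
\end{enumerate}

\section{References}

\begin{enumerate}
\item{{\bf [AT]} I. Agol and C. C. Tsang, Dynamics of Veering Triangulations:
Infinitesimal Components of their Flow Graphs and Applications, {\it Algebr.
Geom. Topol.}, {\bf 24} (2024).}
\item{{\bf [BFM]} T. Barthelm\'e, S. Fenley and K. Mann, Reconstructing Flows
from the Orbit Space, arXiv:2509.01594.}
\item{{\bf [BM]} T. Barthelm\'e and K. Mann, Pseudo-Anosov Flows: A Plane
Approach, arXiv:2509.15375.}
\item{{\bf [Ca1]} D. Calegari, Foliations Transverse to Triangulations of
$3$-Manifolds, {\it Comm. Anal. Geom.}, {\bf 8} (2000) pp. 133--158.}
\item{{\bf [Ca2]} D. Calegari, Useful Branched Surfaces which Carry Nothing,
arXiv:math/0010146.}
\item{{\bf [Ca3]} D. Calegari, Universal Circles for Quasigeodesic Flows,
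{\it Geom. Topol.}, {\bf 10} (2006) pp. 2271--2298.}
\item{{\bf [CL]} D. Calegari and I. Loukidou, CaTherine Wheels,
arXiv:2604.24619.}
\item{{\bf [Fa]} A. Fathi, Homotopical Stability of Pseudo-Anosov
Diffeomorphisms, {\it Ergodic Theory Dynam. Systems}, {\bf 10} (1990)
pp. 287--294.}
\item{{\bf [Fe]} S. Fenley, Anosov Flows in $3$-Manifolds, {\it Ann. of Math.},
{\bf 139} (1994) pp. 79--115.}
\item{{\bf [FM]} S. Fenley and L. Mosher, Quasigeodesic Flows in Hyperbolic
$3$-Manifolds, {\it Topology}, {\bf 40} (2001) pp. 503--537.}
\item{{\bf [FL]} S. Frankel and M. Landry, From Quasigeodesic to Pseudo-Anosov
Flows, arXiv:2510.02217.}
\item{{\bf [Fr]} D. Fried, Transitive Anosov Flows and Pseudo-Anosov Maps,
{\it Topology}, {\bf 22} (1983) pp. 299--303.}
\item{{\bf [GKP]} R. Geroch, E. Kronheimer and R. Penrose, Ideal Points in
Space-Time, {\it Proc. Roy. Soc. London A}, {\bf 327} (1972) pp. 545--567.}
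\item{{\bf [Gu]} V. Guirardel, C\oe ur et nombre d'intersection pour les
actions de groupes sur les arbres, {\it Ann. Sci. \'Ecole Norm. Sup.},
{\bf 38} (2005) pp. 847--888.}
\item{{\bf [Ha]} M. Handel, Global Shadowing of Pseudo-Anosov Homeomorphisms,
{\it Ergodic Theory Dynam. Systems}, {\bf 5} (1985) pp. 373--377.}
\item{{\bf [IM]} T. Inaba and S. Matsumoto, Nonsingular Expansive Flows on
$3$-Manifolds and Foliations with Circle Prong Singularities, {\it Japan. J.
Math.}, {\bf 16} (1990) pp. 329--340.}
\item{{\bf [Is]} I. Ishii, Flows and Spines, {\it Tokyo J. Math.}, {\bf 9}
(1986) pp. 505--525.}
\item{{\bf [Ju]} J. Jun, $(-2,3,7)$-Pretzel Knot and Reebless Foliation,
{\it Topology Appl.}, {\bf 145} (2004) pp. 209--232.}
\item{{\bf [MT]} K. Mann and S. Taylor, A Characterization of Pseudo-Anosov
Orbit Spaces via Bifoliated Planes, arXiv:2606.16588.}
\item{{\bf [Mo]} L. Mosher, Dynamical Systems and the Homology Norm of a
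$3$-Manifold I, {\it Duke Math. J.}, {\bf 65} (1992) pp. 449--500.}
\item{{\bf [Pap]} P. Papasoglu, Strongly Geodesically Automatic Groups are
Hyperbolic, {\it Invent. Math.}, {\bf 121} (1995) pp. 323--334.}
\item{{\bf [Pat]} M. Paternain, Expansive Flows and the Fundamental Group,
{\it Bol. Soc. Brasil. Mat.}, {\bf 24} (1993) pp. 179--199.}
\item{{\bf [Sh]} M. Shannon, Hyperbolic Models of Transitive Topological Anosov
Flows in Dimension Three, {\it Ann. Sci. \'Ecole Norm. Sup.}}
\end{enumerate}

\end{document}
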